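# Divisible convex sets with isolated simplices of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $2\le k<n$ we construct a closed properly convex projective $n$-manifold with Zariski dense holonomy, whose fundamental group is hyperbolic relative to free abelian subgroups of maximal rank $k$. This answers a question of Blayac and Viaggi. Taking $k=n-1$ realizes diagonalizable generalized cusps in every dimension, the case left open by Bobb.

## 1. Introduction

A properly convex domain $\Omega\subset\mathbb{RP}^n$ is *divisible* if a discrete group of projective transformations acts cocompactly on it. An open simplex $S\subset\Omega$ is *properly embedded* if $\partial S\subset\partial\Omega$. Such simplices are the analogues of flats in nonpositive curvature.

### Previous results

Benoist [Be4] constructed irreducible divisible domains in dimensions $3\le n\le7$ whose groups are hyperbolic relative to virtually abelian subgroups of rank $n-1$. Ballas–Danciger–Lee [BDL] and Choi–Lee–Marquis [CLM2] gave further examples. The recent account in [RSS, §1.1] records such examples for $n\le8$. Choi–Lee–Marquis [CLM1] obtained some smaller ranks, again for $n\le8$. Above dimension three, these constructions rely on special Coxeter polytopes.

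Blayac and Viaggi [BV] constructed irreducible, non-symmetric, non-strictly convex divisible domains in every dimension $n\ge3$. Their peripheral subgroups are products of $\mathbb Z$ with lattices in $\mathrm{SO}(n-2,1)$, so they are not abelian for $n\ge4$. They asked whether examples with *abelian* peripheral subgroups exist in every dimension $n>6$ [BV, Question 1.4].

Generalized cusps were classified by Leitner [Le] in dimension three and by Ballas–Cooper–Leitner [BCL] in general. They have types $0,\dots,n$, and type $n$ is the diagonalizable one. Ballas–Marquis [BM] and Bobb [Bo1] realized all types less than $n$ as ends of convex projective manifolds in every dimension. Bobb left type $n$ open.

### New results

**Theorem A.** *Let $2\le k<n$. There is a closed properly convex projective $n$-manifold $M=\Omega/\Gamma$ with the following properties.*

1. *$\Gamma$ is hyperbolic relative to finitely many free abelian subgroups. Their ranks lie between $2$ and $k$, and rank $k$ occurs.*
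2. *The largest dimension of a properly embedded simplex in $\Omega$ is $k$. One such simplex covers an embedded $k$-torus in $M$.*
3. *$\Omega$ is irreducible, non-symmetric and not strictly convex, and $\Gamma$ is Zariski dense.*

**Corollary B.** *For every $n\ge3$ there is a properly convex $n$-manifold, with fundamental group not virtually abelian, that is the union of a compact core and a nonempty finite collection of generalized cusps of type $n$.*

We do not claim that the manifolds of Corollary B admit complete hyperbolic metrics.

### Method

Leitner [Le] recognizes the abelian groups that occur in cusps by finding an invariant hypersurface and testing its convexity locally. Our proof also tests convexity locally, on a $C^1$ hypersurface made of pieces of quadrics. Each piece is a hyperbolic cube, and it can be placed in a closed arithmetic hyperbolic manifold. Cutting and regluing these manifolds produces $M$. The hypersurface extends over $M$ and proves its convexity.

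Passing from one quadric to the next is projective bending [JM]. The arithmetic pieces are inspired by strict hyperbolization [CD]. The quadrics come from Cauchy kernels on curves, whose rank-one transformations and positivity are classical; see [Fa, LKMV].

## 2. Cubical systems

Let $V=\mathbb R^{k+1}$ and let $\Delta\subset\mathbb P(V)$ be the open positive simplex. A **cubical system** consists of quadratic forms $q_z$ and linear forms $\ell_{z,j}$ on $V$, for $z\in\mathbb Z^k$ and $1\le j\le k$, satisfying the following conditions.

* **(S1)** $q_{z+e_j}-q_z\in\mathbb R\,\ell_{z,j}^2$.
* **(S2)** $q_z$ has signature $(k,1)$. The inequalities $\ell_{z-e_j,j}\ge0\ge\ell_{z,j}$, for $1\le j\le k$, define the cone over a combinatorial $k$-cube $P_z\subset\Delta\cap\{q_z<0\}$. Each $j$ gives a pair of opposite facets.
* **(S3)** $P_z$ and $P_{z+e_j}$ have the same facet in $\ker\ell_{z,j}$.
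* **(S4)** $q_z$ is positive definite on $\ker\ell_{z-e_j,j}\cap\ker\ell_{z,j}$.
* **(S5)** There are $N\ge3$ and positive diagonal matrices $T_1,\dots,T_k$ such that $T_j$ carries $q_z$ to $q_{z+Ne_j}$, and $P_z$ to $P_{z+Ne_j}$, respecting the labels of facets.

Condition (S4) says that opposite facets of the hyperbolic cube $P_z$ span ultraparallel hyperplanes.

The system is **arithmetic** if it is defined over a totally real number field $\mathbb K\subset\mathbb R$, $\mathbb K\ne\mathbb Q$, and each $q_z$ is positive definite under every other embedding of $\mathbb K$.

**Lemma 2.1.** *Let $n_j^0,n_j^1\in\mathbb R^r$ for $1\le j\le r$. Suppose that each choice $(n_1^{z_1},\dots,n_r^{z_r})$ is a basis, and that the cones spanned by two choices differing in one index lie on opposite sides of their common facet. Then the $2^r$ cones form a complete fan. The hypothesis is preserved if both $n_j^0$ and $n_j^1$ are negated.*

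*Proof.* The links of the cones form an abstract $(r-1)$-sphere mapping to $S^{r-1}$. The case $r=1$ is clear. For $r=2$ the map is a covering of total angle less than $4\pi$, hence a homeomorphism. For $r\ge3$, induction applied transversally to each face shows that it is a local homeomorphism, hence a homeomorphism. The last assertion follows by comparing signs of determinants. ∎

**Lemma 2.2.** *The cubes $P_z$ tile $\Delta$ with the combinatorics of the standard cubulation of $\mathbb R^k$. In particular, the $T_j$ generate a group $\mathbb Z^k$ acting freely and cocompactly on $\Delta$.*

*Proof.* Glue the cubes abstractly using (S3). By Lemma 2.1, the resulting map $\mathbb R^k\to\Delta$ is a local homeomorphism. The $T_j$ preserve the complete flat metric on $\Delta$ given by logarithmic coordinates. Its pullback is periodic, hence complete. So the map is a covering, and therefore a homeomorphism. ∎

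## 3. Existence of cubical systems

### 3.1. Forms from a curve

Let $C$ be a smooth projective curve of genus $g$, with an involution $\sigma$ having fixed points. Write $\pi:C\to\bar C=C/\sigma$. Let $L$ be a line bundle with an isomorphism $L\otimes\sigma^*L\cong\omega_C$.

Meromorphic sections $f,f'$ of $L$ give a $1$-form $\langle f,f'\rangle=f\cdot\sigma^*f'$. We have
$$\sigma^*\langle f,f'\rangle=-\langle f',f\rangle .$$
Indeed, the isomorphism is unique up to a scalar, and evaluation at a fixed point determines the sign.

Choose points $x_0,\dots,x_k$, and points $s_{j,m}$ for $1\le j\le k$ and $m\in\mathbb Z/N$. We require these points and their $\sigma$-images to be all distinct. Define
$$D_0=0,\qquad D_{z+e_j}=D_z+s_{j,z_j},\qquad L_z=L(\sigma D_z-D_z),\qquad E_j=\sum_m s_{j,m}.$$
Assume that

* **(H1)** $H^0(L_z)=0$ for all $z$;
* **(H2)** each $E_j$ is linearly equivalent to a pullback from $\bar C$.

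Let $V$ be the space of simple principal parts of sections of $L$ at $\sigma x_0,\dots,\sigma x_k$. Since $\deg L_z=g-1$, condition (H1) gives, for each $v\in V$, a unique meromorphic section $f_{z,v}$ of $L_z$ with principal parts $v$ and no other poles. Put
$$q_z(v,w)=\sum_{a=0}^k\operatorname{Res}_{\sigma x_a}\langle f_{z,v},f_{z,w}\rangle,\qquad \ell_{z,j}(v)=f_{z,v}(s_{j,z_j}).$$
The last value is taken in a chosen trivialization of the fibre of $L_z$.

**Lemma 3.1.** *The forms $q_z$ are symmetric and satisfy (S1). For $j\ne l$, the forms $\ell_{z,j},\ell_{z,l},\ell_{z+e_l,j},\ell_{z+e_j,l}$ span at most a plane. There are diagonal maps $T_j$ carrying $q_z$ to $q_{z+Ne_j}$ and $\ker\ell_{z,l}$ to $\ker\ell_{z+Ne_j,l}$.*

*Proof.* The form $\langle f_{z,v},f_{z,w}\rangle$ has poles only at the $x_a$ and $\sigma x_a$. Its residues at the $x_a$ sum to $-q_z(w,v)$. The residue theorem gives symmetry.

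If $\ell_{z,j}(v)=0$, uniqueness gives $f_{z+e_j,v}=f_{z,v}$. The residues defining $q_z(w,v)$ depend only on $w$ and $f_{z,v}$. Thus $\ker\ell_{z,j}$ lies in the radical of $q_{z+e_j}-q_z$, which is (S1). The same equality shows that $\ell_{z+e_j,l}$ and $\ell_{z,l}$ are proportional on $\ker\ell_{z,j}$.

By (H2), choose a function $h$ whose divisor is $E_j$ minus a pullback. Then $\lambda_j=h/\sigma^*h$ has divisor $E_j-\sigma E_j$ and satisfies $\lambda_j\sigma^*\lambda_j=1$. Multiplication by $\lambda_j$ identifies $L_z$ with $L_{z+Ne_j}$ and preserves the pairing. Take $T_j=\pm\operatorname{diag}(\lambda_j(\sigma x_a))$. ∎

We now find a real curve for which the inequalities in (S2)–(S5) also hold.

### 3.2. The curve and its kernels

Take Riemann spheres $\Sigma_0,\dots,\Sigma_k$. For $j\ge1$, join $\Sigma_j$ to $\Sigma_0$ by $2k$ necks, indexed by $e=(j,l)$ for $1\le l\le k$ and by their conjugates $\bar e$. A neck has real parameters $w_e,p_e$ and $\alpha_e>0$, with
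$$w_{\bar e}=-w_e,\qquad p_{\bar e}=-p_e,\qquad\alpha_{\bar e}=\alpha_e.$$
For a small $\delta>0$, set
$$p_{jl}=\sqrt{l^2+\delta(l^2-j^2)},\qquad w_{jl}=l+1\ \ (l\ne j),\qquad\alpha_{jj}=1.$$
The parameters $w_{jj}$, near $1$, and $\alpha_{jl}$ for $l\ne j$ will be chosen below. Call $(j,j)$ the *main neck* of $\Sigma_j$.

For small $\eta>0$, remove discs of radius $\eta\alpha_e$ about $iw_e\in\Sigma_j$ and $ip_e\in\Sigma_0$. Glue by
$$(t-iw_e)(t'-ip_e)=\eta^2\alpha_e^2,\tag{1}$$
where $t$ and $t'$ are the coordinates on $\Sigma_j$ and $\Sigma_0$. The resulting curve $C$ has genus $g=2k^2-k$, a real structure $t\mapsto\bar t$, and an involution $\sigma(t)=-t$ with $2k+2$ fixed points. Hence $\bar C$ has genus $g-k^2$. The right half-planes form a bordered surface $C^+\subset C$.

Let $\mathcal G\cong U(1)^{k^2}$ be the group of tuples $\chi=(\chi_e)$ of unit complex numbers with $\chi_{\bar e}=\overline{\chi_e}$. Define a real line bundle $L_\chi$ as follows. Its sections are functions $f_j$ on the spheres, of order $O(1/t)$ at infinity, glued by
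$$f_j(t)=\frac{\chi_e\eta\alpha_e}{t-iw_e}\,f_0(t').\tag{2}$$
The formula $\langle f,f'\rangle=f(t)f'(-t)\,dt$ identifies $L_\chi\otimes\sigma^*L_\chi$ with $\omega_C$.

For a holomorphic section $f$, the holomorphic form $f(t)\overline{f(-\bar t)}\,dt$ equals $|f|^2dt$ on $\partial C^+$. Cauchy's theorem therefore gives $H^0(L_\chi)=0$.

For a real point $b\neq0,\infty$ on one of the spheres, let $S_\chi(\cdot,b)$ be the section whose only pole is at $\sigma b$, with principal part $1/(t+b)$. For positive real points $a,b$, the residue theorem gives
$$S_\chi(a,b)=\frac1{2\pi}\int_{\partial C^+}S_\chi(t,b)\overline{S_\chi(t,a)}\,|dt|.$$
Sections with distinct poles are linearly independent. Consequently,
$$\text{the matrix of }S_\chi\text{ at distinct positive real points is positive definite.}\tag{3}$$

We need the following estimates as $\eta\to0$:
$$S_\chi(a,b)=\begin{cases}
\dfrac1{a+b}+O(\eta^2),&a,b\text{ on the same sphere},\\[2mm]
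O(\eta^2),&a\in\Sigma_j,\ b\in\Sigma_l,\ j\ne l,\ j,l\ge1,\\[2mm]
\displaystyle\eta\sum_{e\text{ at }\Sigma_j}\frac{\chi_e\alpha_e}{(a-iw_e)(b+ip_e)}+O(\eta^3),&a\in\Sigma_j,\ j\ge1,\ b\in\Sigma_0.
\end{cases}\tag{4}$$
For fixed $\delta$, they are uniform in $\chi$ and locally uniform in the other parameters.

To prove them, transport $1/(t+b)$ by (2) along every non-backtracking path in the graph of spheres and necks. A path of length $m\ge1$ gives a simple fraction whose residue is at most $(c\eta)^m$, for a constant $c$. Its pole is within $O(\eta^2)$ of the centre of the last removed disc. The number of paths grows exponentially, so the sum converges for small $\eta$. Appending or deleting a neck shows that the sum satisfies (2). It therefore equals $S_\chi(\cdot,b)$, and its first terms give (4).

### 3.3. Multipliers

Let $s\in\Sigma_j$, $j\ge1$, be real and near $1/2$ or $2$. Transport the pair $(s,-s)$ by (1) along non-backtracking paths, obtaining pairs $(u,-\bar u)$. On each sphere define
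$$\beta_s(t)=\prod_{\text{paths ending there}}\frac{t-u}{t+\bar u}.$$
When $s$ is near $2$, change its sign on $\Sigma_j$.

Paths of length at least $m$ contribute $O(\eta^{2m})$ to $\sum|u+\bar u|$, so the product converges. It has divisor $s-\sigma s$ and satisfies $\beta_s(t)\beta_s(-t)=1$. On the real axes it is real. Up to a factor $1+O(\eta^2)$, it equals $\pm(t-s)/(t+s)$ on the real axis of $\Sigma_j$ and $1$ on the others.

Across a neck $e$ we have $\beta_s(t)=b_e(s)\beta_s(t')$, where $b(s)\in\mathcal G$. Indeed, matching factors gives
$$b_e(s)=\pm\prod\frac{iw_e-u}{iw_e+\bar u}\Big/\prod\frac{ip_e-u}{ip_e+\bar u}.$$
The products run over paths to the two respective ends of $e$ whose last step is not $e$.

For the one-step path $f$ we have $u+\bar u=2\eta^2\alpha_f^2s/(s^2+w_f^2)$. Thus, on the main necks,
$$b_{jj}(s)=\pm\frac{iw_{jj}-s}{iw_{jj}+s}+O(\eta^2),\tag{5}$$
$$\arg b_{ll}(s)=-4l\eta^2\sum_{m=1}^k\frac{\alpha_{jm}^2\,s}{(s^2+w_{jm}^2)(l^2-p_{jm}^2)}+O(\eta^4)\qquad(l\ne j).\tag{6}$$

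**Lemma 3.2.** *The map $(s_1,\dots,s_{2g})\mapsto\prod b(s_r)\in\mathcal G$ is a submersion at every tuple of distinct points.*

*Proof.* Constant gluing factors define a homomorphism $\mathcal G\to\operatorname{Pic}^0(C)$, which sends $b(s)$ to $[s-\sigma s]$. The derivative of this class pairs with a $\sigma$-anti-invariant holomorphic form $\omega$ to give $2\omega(s)$. These forms make up a space of dimension $k^2$, and no nonzero one vanishes at $2g$ points. The derivatives therefore span a complex space of dimension $k^2$. So the real rank is at least $k^2=\dim\mathcal G$. ∎

Suppose a sequence consists of at least three blocks of $2g$ distinct points. By the lemma, we can move one point slightly and restore the total product by moving another block. Thus an arbitrarily small perturbation makes all the points distinct without changing the product.

### 3.4. Making the system periodic

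The multipliers on the main necks will control the shapes of the cubes, so they must not drift. The auxiliary necks are there to cancel the drift (6).

Choose distinct $r_1,\dots,r_g$ within $\epsilon$ of $1/2$. On each $\Sigma_j$, $j\ge1$, take the ordered block
$$\mathcal B_j=(r_1,r_1^{-1},\dots,r_g,r_g^{-1}),$$
and write $b(\mathcal B_j)$ for the product of its multipliers.

**Lemma 3.3.** *For small $\delta$, and then small $\eta$, the free parameters can be chosen so that $b_{ll}(\mathcal B_j)=1$ for all $j,l$. Moreover $w_{jj}\to1$ as $\eta\to0$, and $\alpha_{jl}=O(\sqrt\delta)$ for $l\ne j$.*

*Proof.* Put $\mu(w)=\sum_{s\in\mathcal B_j}s/(s^2+w^2)$. Take arguments in the required equations, and divide by $\eta^2$ when $l\ne j$. By (5) and (6), they converge locally uniformly, up to nonzero constant factors, to
$$\sum_{m=1}^g\big(\arctan(r_m/w_{jj})-\arctan(r_mw_{jj})\big)=0,$$
$$\sum_{m=1}^k\frac{\alpha_{jm}^2\,\mu(w_{jm})}{l^2-p_{jm}^2}=0\qquad(l\ne j).$$
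The first equation has the simple root $w_{jj}=1$.

The other equations are linear in the unknowns $a_{jl}=\alpha_{jl}^2\mu(w_{jl})/\delta$. As $\delta\to0$, they tend to
$$\frac{\mu(1)-a_{jl}}{l^2-j^2}=0.$$
For small $\delta$, the system therefore has a nondegenerate solution with $a_{jl}$ near $\mu(1)>0$. By Brouwer degree, a solution persists for small $\eta$. ∎

From now on, $o(1)$ denotes a quantity that can be made arbitrarily small by choosing $\epsilon$ and $\delta$ small, and then $\eta$ small.

Fix such a curve. Since $\mathcal G$ is compact, there are arbitrarily large $m$ for which all the $b(\mathcal B_j)^m$ are arbitrarily close to $1$. Repeat $\mathcal B_j$ this many times. Use Lemma 3.2 to perturb the last block so that the total multiplier is exactly $1$. The resulting divisor $E'_j$ satisfies $E'_j\sim\sigma E'_j$, and so $2E'_j\sim\pi^*\pi_*E'_j$.

Write this sequence twice, and perturb it to a sequence $(s_{j,m})_{m\in\mathbb Z/N}$ of distinct points, still with total multiplier $1$. The $\sigma$-invariant classes of degree $N$ form finitely many cosets of $\pi^*\operatorname{Pic}^0(\bar C)$. Hence (H2) survives a small perturbation.

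Define $\beta_z$ and $b(D_z)$ by extending $\beta_s$ and $b(s)$ multiplicatively to the divisors $D_z$. Unperturbed complete blocks contribute exactly $1$ on all main necks, and our perturbations can have arbitrarily small total effect. Thus (5) and (6) give, uniformly in $z$,
$$b_{jj}(D_z)=\begin{cases}1+o(1),&z_j\text{ even},\\(3+4i)/5+o(1),&z_j\text{ odd}.\end{cases}\tag{7}$$

### 3.5. Checking the inequalities

Take $x_0=-1\in\Sigma_0$ and $x_j=1\in\Sigma_j$. Let $L=L_\chi$, where $\chi$ is chosen so that
$$\frac{\chi_{jj}}{ij-1}=\rho_j(i-3),\qquad\rho_j=\big(10(j^2+1)\big)^{-1/2}.$$
Put $\chi_z=\chi/b(D_z)$. Multiplication by $\beta_z$ identifies $L_{\chi_z}$ with $L_z$, so (H1) holds. We obtain
$$f_{z,v}=\beta_z\sum_av_a\beta_z(x_a)S_{\chi_z}(\cdot,x_a),$$
$$q_z(v)=\sum_{a,b}v_av_b\,\beta_z(x_a)\beta_z(x_b)\,S_{\chi_z}(x_a,x_b).\tag{8}$$

All the $\beta_z(x_a)$ are positive. For a given $z$, use the coordinates
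$$u_0=\eta\beta_z(x_0)v_0,\qquad u_j=\beta_z(x_j)v_j,\qquad u'=(u_1,\dots,u_k).$$
By (4),
$$q_z=\Big(-\frac1{2\eta^2}+O(1)\Big)u_0^2+O(|u_0||u'|)+\tfrac12|u'|^2+O(\eta^2|u'|^2).\tag{9}$$

For $s=s_{j,z_j}$, normalize $\ell_{z,j}(v)$ to be $(1+s)(f_{z,v}/\beta_z)(s)$. The auxiliary necks contribute $O(\sqrt\delta)$ to its coefficient of $u_0$. By (7), the main neck and its conjugate contribute, up to $o(1)$,
$$3\rho_j\operatorname{Re}\frac{i-3}{\frac12-i}\quad(z_j\text{ even}),\qquad 6\rho_j\operatorname{Re}\frac{(i-3)(3-4i)}{5(2-i)}\quad(z_j\text{ odd}).$$
Both numbers equal $-6\rho_j$. Hence
$$\ell_{z,j}=u_j-(6\rho_j+o(1))u_0+O(\eta^2|u'|).$$
Passing from $z-e_j$ to $z$ multiplies $u_j$ by $1/3+o(1)$, and the other coordinates by $1+O(\eta^2)$. So, up to a positive factor,
$$\ell_{z-e_j,j}=u_j-(2\rho_j+o(1))u_0+O(\eta^2|u'|).$$

In the chart $u_0=1$, the polytope $P_z$ is therefore a small perturbation of the box $\prod_j[2\rho_j,6\rho_j]$. Together with (9), this proves (S2).

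By Lemma 3.1, the two facets in (S3) are bounded by the same hyperplanes of $\ker\ell_{z,j}$. They are close to the same box, so they have a common interior point and coincide.

On $\ker\ell_{z-e_j,j}\cap\ker\ell_{z,j}$ we have $u_0=O(\eta^2|u'|)$. There (9) gives $q_z=(\frac12+O(\eta^2))|u'|^2$, which proves (S4).

Finally, $\lambda_j=\pm\beta_{Ne_j}$, so $T_j$ can be taken positive. This gives (S5). We have constructed a cubical system.

## 4. Arithmetic cubical systems

We use the following case of Moret-Bailly's theorem [MB].

> Let $\mathcal M$ be a smooth, geometrically irreducible, quasi-projective variety over $\mathbb Q$, and let $U\subset\mathcal M(\mathbb R)$ be nonempty and open. Then $\mathcal M$ has a point over a totally real number field whose images under all real embeddings lie in $U$.

**Proposition 4.1.** *Arithmetic cubical systems exist for every $k\ge2$.*

*Proof.* Start with the data of Section 3. By (3) and (8), replacing $x_0=-1$ by any positive point of $\Sigma_0$ makes every $q_z$ positive definite. We will arrange that Galois conjugation has this effect.

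*Step 1: an auxiliary pencil.* There are disjoint, linearly equivalent, reduced divisors $G_0,G_\infty$ of degree $d>2g$ on the real axis of $\Sigma_0$, such that $-1\in G_\infty$ and all their other points are positive.

To see this, note that $t\mapsto[t-\infty]$ maps the real circle of $\Sigma_0$ into the identity component $J$ of $\operatorname{Pic}^0(C)(\mathbb R)$. As in Lemma 3.2, the sum map to $J$ is a submersion at any $2g$ distinct positive points. Since $J$ is compact and connected, a sufficiently long sum of copies of a nonempty open set is all of $J$. Thus, for a suitable large $d$ and any reduced positive $G_0$ of degree $d$, we can find $G_\infty\sim G_0$ consisting of $-1$ and blocks of positive points. Remove coincidences by the perturbation described after Lemma 3.2.

*Step 2: a parameter space.* Mark enough additional real points of $C$ to eliminate automorphisms. Let $\mathcal M$ parametrize tuples
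$$(C,\sigma,\ x_1,\dots,x_k\text{ and the additional points},\ L,\ E_1,\dots,E_k,\ G_0,G_\infty)$$
with the same discrete invariants as ours. We impose $L\otimes\sigma^*L\cong\omega_C$, condition (H2), and $G_0\sim G_\infty$.

This variety is defined over $\mathbb Q$. It is smooth and geometrically irreducible, because it is built in the following stages.

* The marked pairs $(C,\sigma)$ form a smooth irreducible moduli space. Indeed, double covers with a given base genus and a given positive number of branch points are all topologically equivalent.
* Since $\pi$ is ramified, $\pi^*$ is injective on Picard groups and the norm map has connected kernel [Mu]. So the choices of $L$ form a torsor under the Prym variety.
* Since $N>2g$, the choices of each effective divisor $E_j$ form a projective bundle over $\operatorname{Pic}^{N/2}(\bar C)$.
* The pairs $(G_0,G_\infty)$ form a product of two projective bundles over $\operatorname{Pic}^d(C)$.

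Choose a small neighbourhood $U$ of our point in $\mathcal M(\mathbb R)$. Throughout $U$, the divisors consist of distinct real points, labelled by continuity. Condition (H1) is open and, by periodicity, involves only finitely many $z$. The identities of Lemma 3.1 hold throughout $U$. Given those identities, the remaining requirements are finitely many open conditions.

After shrinking $U$, we therefore have the following, with suitable signs for the pairing and the trivializations. If $x_0$ is near the distinguished point of $G_\infty$, we obtain a cubical system. If $x_0$ is near any other point of $G_0+G_\infty$, all the $q_z$ are positive definite.

*Step 3: the field.* Moret-Bailly's theorem gives a tuple over a totally real field $\mathbb K_1\subset\mathbb R$ with all its conjugates in $U$. All conjugates of the points of the $E_j$ are real. Adjoin their coordinates and $\sqrt2$; the field remains totally real. Since $C$ has a rational point, $L$ and its pairing can be defined over $\mathbb K_1$. By weak approximation, scale the pairing to have the required sign at every real place.

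Take $h\in\mathbb K_1(C)$ with divisor $G_0-G_\infty$. Choose $c\in\mathbb K_1$ very large under the identity embedding and very close to zero under all the others. Every conjugate of the fibre $h^{-1}(c)$ then consists of real points. These are near $G_\infty$ for the identity embedding, and near the conjugate of $G_0$ otherwise.

Let $x_0\in h^{-1}(c)$ be the point near the distinguished point of $G_\infty$, and put $\mathbb K=\mathbb K_1(x_0)$. This field is totally real. Every non-identity embedding sends $x_0$ near one of the non-distinguished points. The construction of §3.1 is defined over $\mathbb K$, so it gives an arithmetic cubical system. ∎

## 5. Compatible hyperbolic manifolds

Fix an arithmetic cubical system. Replace $V$ by $V\oplus\mathbb R^{n-k}$ and add the standard positive form to each $q_z$. Extend the $\ell_{z,j}$ by zero and the $T_j$ by the identity.

For a face $F$ of the tiling of $\Delta$, put $V_F=\operatorname{span}(F)\oplus\mathbb R^{n-k}$. By (S1), all the cubes containing $F$ induce the same Lorentzian form on $V_F$ and give it the same orthogonal complement. Let $X_F\subset\mathbb P(V_F)$ be the associated hyperbolic space. Let $G_F$ be the identity component of $\mathrm{SO}(V_F)$, acting trivially on that complement. Then $G_A\subset G_F$ whenever $A\subset F$. We write $X_z$ for $X_{P_z}\cong\mathbb H^n$.

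All choices below are made equivariantly under the $T_j$, so only finitely many are needed. Choose base points $o_F\in F$, and a bound $D$ for the diameters of the cubes. When working in $X_F$, we allow the empty face, with $X_\emptyset=\{o_F\}$ and trivial group.

If two faces $A,B$ of $F$ meet, then $X_A\cap X_B=X_{A\cap B}$. If they are nonempty and disjoint, then $X_A$ and $X_B$ have disjoint closures, by (S4). Hence there is an increasing function $c(t)\ge t$ such that
$$d(x,X_A)\le t,\quad d(x,X_B)\le t\quad\Longrightarrow\quad d(x,X_{A\cap B})\le c(t).\tag{10}$$

**Proposition 5.1.** *For every $R>0$ there are torsion-free cocompact lattices $\Gamma_F\subset G_F$, with $\Gamma_A\subset\Gamma_F$ for $A\subset F$, such that for all faces $A,B$ of $F$ and all $\gamma\in\Gamma_F$,*
$$d(\gamma X_A,X_B)\le R\quad\Longrightarrow\quad\gamma\in\Gamma_B\Gamma_A.\tag{$P_R$}$$
*Moreover, nontrivial elements of $\Gamma_z=\Gamma_{P_z}$ move every point of $X_z$ by more than $R$.*

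The proof is a combination argument in the spirit of [BC]. It uses the theorem that geometrically finite subgroups of arithmetic hyperbolic lattices of simplest type are separable [BHW, Corollary 1.12].

*Proof.* The $\mathbb K$-structure determines a commensurability class of cocompact arithmetic lattices in each $G_F$. Working downwards in dimension, choose torsion-free members $\Lambda_F$ with $\Lambda_A\subset\Lambda_F$. By residual finiteness, we may impose the displacement condition in top dimension.

We now choose finite-index subgroups $\Gamma_F\subset\Lambda_F$, working upwards. For vertices, residual finiteness gives $(P_{R'})$ with $R'$ as large as we wish. It suffices to show that, for large $R'$, property $(P_{R'})$ for the proper faces of $F$ yields $(P_{R'-C})$ for a suitable $\Gamma_F$. Here $C$, and the constants $C_i$ below, depend only on the cubical system and $n$.

Let $H\subset\Lambda_F$ be generated by the groups of the proper faces. Let $U_A$ be the closed $D$-neighbourhood of $X_A$ in $X_F$. It is convex and contains $o_F$. For $x\in U_A$ and $x'\in U_B$, thinness of the triangle $(o_F,x,x')$ and (10) give a point $x''\in U_A\cap U_B$ with
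$$d(x,x'')+d(x'',x')\le d(x,x')+C_1.\tag{11}$$

A *chain* consists of points $y_0,\dots,y_m$ and cosets $h_1\Gamma_{A_1},\dots,h_m\Gamma_{A_m}$ in $H$, labelled by proper faces. We require consecutive cosets to meet, and $y_{i-1},y_i\in h_iU_{A_i}$. Its *cost* is
$$\sum_{i=1}^m\big(d(y_{i-1},y_i)+C_1+2\big).$$
Fix the endpoints and the first and last labelled cosets. Chains with these data exist, because the face groups generate $H$. Choose one whose cost is within $1$ of the infimum. Using (11) to replace $y_i$ shows that
$$d(y_{i-1},y_i)+d(y_i,y_{i+1})\le d(y_{i-1},y_{i+1})+C_1+1.\tag{12}$$

We claim that $d(y_{i-1},y_i)>R'-C_2$ for $1<i<m$. Translate so that the three relevant cosets are $\gamma\Gamma_A$, $\Gamma_{A'}$ and $\gamma'\Gamma_B$, with $\gamma,\gamma'\in\Gamma_{A'}$. By (10), the two points are uniformly close to $\gamma X_{A\cap A'}$ and $\gamma'X_{B\cap A'}$. If the claim fails, $(P_{R'})$ for $A'$ shows that $\gamma\Gamma_A$ meets $\gamma'\Gamma_B$. We can then delete the middle coset and use (11) to replace $y_{i-1},y_i$ by one point. This lowers the cost by at least $2$, a contradiction.

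The broken geodesic through the $y_i$ thus has bounded Gromov products at its corners, by (12), and long interior segments. For large $R'$, the standard broken-geodesic estimate in hyperbolic space shows that it is a uniform quasigeodesic, and that
$$d(y_0,y_m)\ge\sum_i d(y_{i-1},y_i)-(m-1)C_3.\tag{13}$$

Each $\Gamma_A$ is cocompact on $U_A$, so these paths stay a bounded distance from $Ho_F$. Hence $Ho_F$ is quasiconvex and $H$ is convex cocompact.

Now let $\gamma\in H$. Take end cosets $\Gamma_B$ and $\gamma\Gamma_A$, with $y_0\in X_B$ and $y_m\in\gamma X_A$. If $m\le2$, then $\gamma\in\Gamma_B\Gamma_A$. If $m\ge3$, then (13) gives $d(y_0,y_m)\ge R'-C_4$. So $H$ satisfies $(P_{R'-C})$ for proper faces, with $C=C_4+1$.

By cocompactness, only finitely many double cosets $\Gamma_B\gamma\Gamma_A$ in $\Lambda_F$ satisfy $d(\gamma X_A,X_B)\le R'-C$. By separability, some finite-index subgroup $\Gamma_F\supset H$ excludes all those that are not in $H$. The cases $A=F$ and $B=F$ are automatic. ∎

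Put $M_F=X_F/\Gamma_F$ and $M_z=X_z/\Gamma_z$. Property $(P_R)$ shows that the $M_F$, for faces $F$ of $P_z$, embed in $M_z$. They intersect exactly as the faces do. For a facet $A$, the hypersurface $M_A$ is two-sided, since $G_A$ preserves the linear form defining it.

## 6. The closed convex manifold

Use the $T_j$ to regard $z$ as an element of $(\mathbb Z/N)^k$. Cut each $M_z$ along its $2k$ hypersurfaces $M_A$. Call a side of $M_A$ *inner* if it corresponds to the side of $X_A$ containing $P_z$, and *outer* otherwise.

Whenever $P_z$ and $P_{z'}$ share a facet $A$, glue the two inner sides of $M_A$ to each other, and the two outer sides to each other. Use the identity of $M_A$ in both cases. Call the resulting compact space $\widehat M$.

**Proposition 6.1.** *Every component of $\widehat M$ is a closed properly convex projective $n$-manifold.*

*Proof.* Consider a point of $M_F$ lying in no smaller stratum, where $F$ has codimension $r$. The $2^r$ cubes containing $F$ project to cones in $V/V_F$ as in Lemma 2.1, spanned by vectors $n_j^{z_j}$. The hypersurfaces of $M_z$ cut a neighbourhood of the point into orthants. Transversally to $M_F$, these are spanned by $\varepsilon_jn_j^{z_j}$, where $\varepsilon\in\{\pm1\}^r$.

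The gluing preserves $\varepsilon$. For each $\varepsilon$, Lemma 2.1 shows that the corresponding orthants fill a neighbourhood in $\mathbb P(V)$ exactly once. This gives projective charts on $\widehat M$. The transition maps are given by the groups $\Gamma_F$ and the $T_j$.

Let $M$ be a component. The transition maps are linear, so the cones over the charts form an affine manifold $\mathcal C\to M$ with fibre $\mathbb R_{>0}$. The forms $q_z$ define a negative function $Q$ on $\mathcal C$, homogeneous of degree two. By (S1), $Q$ is $C^1$. On each piece, $\phi=-\log(-Q)$ has positive definite Hessian. The form $d\phi$ descends to the closed affine manifold $\mathcal C/(v\sim2v)$.

We smooth this form. Take a finite affine atlas, a subordinate partition of unity $\theta_i$, local branches $\phi_i$ of $\phi$, and mollifications $\phi_i^\tau$. Put
$$\phi^\tau=\phi+\sum_i\theta_i(\phi_i^\tau-\phi_i).$$
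This function is smooth. Since $\phi$ is $C^1$, its distributional Hessian is its piecewise Hessian. The Hessians of the mollifications therefore have a uniform positive lower bound. The terms involving derivatives of $\theta_i$ tend to zero, because $\phi_i^\tau\to\phi_i$ in $C^1$. For small $\tau$, the closed form $d\phi^\tau$ has positive definite covariant derivative.

By Koszul's theorem [Ko], a closed affine manifold carrying such a form develops diffeomorphically onto a convex open set containing no line. Here that set is a cone. So $M$ develops diffeomorphically onto a properly convex domain. ∎

## 7. Relative hyperbolicity

Give $\widehat M$ its piecewise hyperbolic length metric. We compare its large balls with finitely many models that do not depend on $R$.

### 7.1. The models

Perform the same cutting and gluing on the spaces $X_z$, for $z\in(\mathbb Z/N)^k$, using only their $2k$ hyperplanes $X_A$. Call the result $Z$.

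Each $X_z$ is cut into $3^k$ convex *cells*. A cell is specified by choosing, for each $j$, either the slab between the $j$-th pair of hyperplanes or one of the two outer half-spaces. Each cell meets $P_z$ in a nonempty face.

On a component $Z_0$ of $Z$, the set $I$ of slab indices is constant. For $j\in I$, the coordinate $z_j$ takes all values. For $j\notin I$, it takes two consecutive values. Each $X_z$ contributes at most one cell to $Z_0$.

The faces just described form a torus of dimension $|I|$, which we call the *core* of $Z_0$. Every nonempty intersection of cells is convex and meets the core in a nonempty convex set. So the inclusion of the core is a homotopy equivalence. Its holonomy is generated by the $T_j$ with $j\in I$, and is faithful by Lemma 2.2.

By (S4), the closure of each cell in the Poincaré ball is a compact manifold with corners, with its walls transverse to the sphere at infinity. Choose collars of the ideal boundaries inductively over the faces, compatibly with the gluing. The formula for the Poincaré metric shows that, outside a compact polyhedron containing the cores, $Z$ is bi-Lipschitz to
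$$Y\times[0,\infty),\qquad dt^2+e^{2t}g_Y.\tag{14}$$
Here $Y$ is a compact piecewise Riemannian polyhedron, and the cells correspond to subpolyhedra of $Y$.

It follows that there is a function $m(r)$ such that two points of a cell at distance at most $r$ in $Z$ are at distance at most $m(r)$ within that cell.

To each core of dimension at least two, attach the cusp
$$\text{core}\times[0,\infty),\qquad dt^2+e^{-2t}g_{\rm core}.$$
Denote the result by $Z^c$.

**Lemma 7.1.** *The universal cover of each component of $Z^c$ is Gromov hyperbolic.*

*Proof.* Take a Lipschitz loop of length $\lambda$. Push the part lying over (14) to $t=0$. Horizontal lengths decrease exponentially, so this sweeps out area $O(\lambda)$ and leaves a loop of length $O(\lambda)$.

Next, lift a Lipschitz deformation retraction of the compact polyhedron onto the core. With the same bounds, this moves the loop into the lifted core and its cusp.

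If $|I|\le1$, the loop now lies in a point or a line and bounds a disc of area zero. Otherwise, push it far up the cusp, sweeping out area $O(\lambda)$, and fill the remaining short loop.

A geodesic space with such a linear isoperimetric inequality is Gromov hyperbolic; see [We, Theorem 1.1]. ∎

### 7.2. Comparing balls

For large $R$, property $(P_R)$ shows that $P_z$ embeds in $M_z$ and meets the hypersurfaces only in its facets. So the cores of $Z$ embed disjointly in $\widehat M$.

**Lemma 7.2.** *Given $r$, if $R$ is large enough, every open $r$-ball in $\widehat M$ is isomorphic to an open $r$-ball in $Z$. The isomorphism preserves centres, length metrics, projective structures and cores.*

*Proof.* Call $x\in X_z$ *$t$-clean* if, for every face $A$ of $P_z$ and every $\gamma\in\Gamma_z$,
$$d(x,\gamma X_A)\le t\quad\Longrightarrow\quad\gamma\in\Gamma_A.$$
The empty face is included. We prove two facts, with $R$ large compared to $t$.

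*(a) Every $\Gamma_z$-orbit contains a $t$-clean point.* Put $t_0=t$ and $t_{i+1}=c(t_i)$, and give $\emptyset$ codimension $k+1$. Choose a minimal face $B$ for which some point $x$ of the orbit satisfies $d(x,X_B)\le t_{\operatorname{codim}B}$.

Suppose $d(x,\gamma X_A)\le t$. By $(P_R)$, we have $\gamma=\gamma_B\gamma_A$ with $\gamma_B\in\Gamma_B$ and $\gamma_A\in\Gamma_A$. By (10), the point $\gamma_B^{-1}x$ is within $t_{\operatorname{codim}B+1}$ of $X_{A\cap B}$. Minimality forces $B\subset A$, and so $\gamma\in\Gamma_A$.

*(b) Let $A$ be the common facet of $P_z$ and $P_{z'}$. If $x\in X_A$ is $(c(t)+2D)$-clean in $X_z$, then it is $t$-clean in $X_{z'}$.* Suppose $d(x,\gamma X_B)\le t$ in $X_{z'}$. By $(P_R)$, we have $\gamma=\gamma_A\gamma_B$. By (10), $x$ is within $c(t)$ of $\gamma_AX_{A\cap B}$. The same holds in $X_z$, with an error of at most $2D$ from the change of base point if $A\cap B=\emptyset$. Cleanness gives $\gamma_A\in\Gamma_{A\cap B}$, and so $\gamma\in\Gamma_B$.

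By (a), a given point of $\widehat M$ has a lift $x\in Z$ that is as clean as we wish. There are only finitely many cells in $Z$. Hence any point of $B_Z(x,r)$ can be reached from $x$ by a bounded number of wall crossings and segments within cells, each of length at most $m(2r)$. By (b), we may assume that all representatives of all points of this ball are $(D+1)$-clean.

The projections $X_z\to M_z$ therefore define a local projective isometry $B_Z(x,r)\to\widehat M$. Cleanness for the empty face shows that the preimage of the cores is exactly the part of the core in the ball. By path lifting, the image is the $r$-ball about the given point.

Two points with the same image have representatives in one $X_z$ that differ by an element of $\Gamma_z$. They lie in the same component of $Z$, hence in the same cell, at distance at most $m(2r)$. If $R>m(2r)$, that element is trivial. So the map is injective. ∎

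### 7.3. Proof of Theorem A

Let $M=\Omega/\Gamma$ be the component of $\widehat M$ containing the $k$-dimensional core $\Delta/\langle T_1,\dots,T_k\rangle$. Form $M^c$ by attaching cusps to its cores of dimension at least two, as above.

By Lemma 7.1, the universal covers of the components of $Z^c$ are all $\delta_0$-hyperbolic, for some $\delta_0$ independent of $R$. Gromov's Cartan–Hadamard theorem [Co, Appendix A] gives a radius $\rho$ such that a simply connected geodesic space is Gromov hyperbolic whenever its $\rho$-balls satisfy the $\delta_0$-four-point condition.

The cores have diameters bounded independently of $R$. So, for large $R$, Lemma 7.2 identifies each $6\rho$-ball of $M^c$ centred in $M$ with such a ball in $Z^c$. The holonomy is faithful both for $M$, by Proposition 6.1, and for the components of $Z$. The two universal covers therefore induce the same covering of this ball, namely the one given by the kernel of its holonomy.

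Consequently, every $\rho$-ball in $\widetilde{M^c}$ whose centre is within $3\rho$ of $\widetilde M$ is isometric to a ball in a model. This also holds for balls deeper in a cusp, since the cusps are identical. Thus $\widetilde{M^c}$ is Gromov hyperbolic.

This space is quasi-isometric to the cusped space of $\Gamma$ with respect to the core groups. By [GM, Theorem 3.25], $\Gamma$ is hyperbolic relative to these groups. This proves (1). The peripheral subgroups are proper, since $\Gamma$ has cohomological dimension $n>k$.

By Lemma 2.2, a component of the preimage of the $k$-dimensional core is an open $k$-simplex. It is closed in $\Omega$, so it is properly embedded. Conversely, a properly embedded $d$-simplex, with its Hilbert metric, is an isometrically embedded normed space of dimension $d$. If $d\ge2$, it lies within bounded distance of a peripheral coset [DS]. Hence $d\le k$, which proves (2).

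The boundary of the simplex contains segments, so $\Omega$ is not strictly convex. A group dividing a reducible domain has a finite-index subgroup with infinite centre, by results of Vey and Benoist [Be2]. This is excluded by (1).

If $\Omega$ were symmetric, $\Gamma$ would be a cocompact lattice in a simple Lie group. In rank one it would not contain $\mathbb Z^2$. In higher rank it would not be hyperbolic relative to proper subgroups [DS]. So $\Omega$ is not symmetric. Finally, a group dividing an irreducible non-symmetric domain is Zariski dense [Be2]. This proves (3). ∎

### 7.4. Proof of Corollary B

Take $k=n-1$. The main theorem of [Bo2] applies to irreducible divisible domains of dimension $n\ge3$ that contain properly embedded $(n-1)$-simplices. It says that these simplices project to finitely many disjoint virtual tori, and that the complementary components are cusped convex projective manifolds with cusps of type $n$.

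Suppose every complementary component in $M$ had virtually abelian fundamental group. These groups have cohomological dimension at most $n-1$, so the adjacent torus groups would have finite index in them. Then $\Gamma$ would commensurate a subgroup $\mathbb Z^{n-1}$, contradicting Theorem A(1). So some component has all the required properties. ∎
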